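\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Global Strichartz Estimates]{Global Strichartz Estimates for Nontrapping Geometries: Endpoints and Weakly Concave Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that outside any smooth convex obstacle, solutions of the wave equation with Dirichlet or Neumann condition satisfy the Strichartz estimates of Minkowski space, globally in time and for all admissible exponents, the Keel--Tao endpoint included. The curvature of the obstacle may vanish to any order. The same holds for every nontrapping metric for which the boundary is weakly concave. We also show that in any nontrapping geometry local Strichartz estimates imply global ones, with no restriction on the dimension or on the admissible exponents.
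\end{abstract}
\maketitle

\section{Introduction}
Let $d\ge2$ and let $\Theta\subset B(0,R)\subset\R^d$ be a compact $C^\infty$ obstacle, possibly empty, with connected complement $\Omega$. Let $g$ be a $C^\infty$ metric on $\overline\Omega$ which is Euclidean for $|x|\ge R$. We study
\begin{equation}\label{wave}
\left\{\begin{aligned}
&(\partial_t^2-\Delta_g)u=F\quad\text{in }\R\times\Omega,\\
&u|_{t=0}=u_0,\qquad \partial_tu|_{t=0}=u_1,\\
&u|_{\partial\Omega}=0\quad\text{or}\quad\partial_\nu u|_{\partial\Omega}=0 .
\end{aligned}\right.
\end{equation}
Put $P=\sqrt{-\Delta_g}$, with the chosen boundary condition, and
\[
\|f\|_{\dot\cH^\gamma}=\|P^\gamma f\|_{L^2},\qquad \|f\|_{\cH^\gamma}=\|(1+P)^\gamma f\|_{L^2},\qquad
\gamma(p,q)=\frac d2-\frac dq-\frac1p .
\]
The geometry is \emph{nontrapping} if all generalized geodesics leave $B(0,R)$ within a fixed time.

\begin{definition}
A pair $2\le p,q\le\infty$ is \emph{admissible} if $\frac2p+\frac{d-1}q\le\frac{d-1}2$ and if, in the case $q=\infty$, $\max(2,\frac4{d-1})<p<\infty$. An admissible pair \emph{satisfies the local estimate} if, for $F=0$ and $\gamma=\gamma(p,q)$,
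\begin{equation}\label{local}
\|u\|_{L^p([0,1];L^q(\Omega))}\le C\big(\|u_0\|_{\cH^\gamma}+\|u_1\|_{\cH^{\gamma-1}}\big).
\end{equation}
\end{definition}

The admissible pairs are exactly those for which the homogeneous Strichartz estimate is true in Minkowski space \cite{KT,FW,GLNY}. Our subject is the global estimate
\begin{equation}\label{global}
\|u\|_{L^p(\R;L^q(\Omega))}\le C\big(\|u_0\|_{\dot\cH^\gamma}+\|u_1\|_{\dot\cH^{\gamma-1}}+\|F\|_{L^{\tilde p'}(\R;L^{\tilde q'}(\Omega))}\big),
\end{equation}
where $(p,q)$ and $(\tilde p,\tilde q)$ are admissible and $\gamma=\gamma(p,q)=1-\gamma(\tilde p,\tilde q)$. When $F=0$ the second pair, and every hypothesis on it, is to be omitted.

After the work of H.~Smith and C.~Sogge in odd dimensions \cite{SS00}, N.~Burq proved the following result, which we state in our notation. For $d\ge3$ it was found independently by J.~Metcalfe \cite{Me}.

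\begin{theorem}[{\cite[Theorem 2]{Bu03}}]\label{thB}
Take the Dirichlet condition and a nontrapping geometry, with $\Theta\neq\emptyset$ if $d=2$. If both pairs satisfy the local estimate and $p>2$, then \eqref{global} holds.
\end{theorem}

The value $p=2$ is allowed in \cite{SS00}, for $d$ odd and $\gamma\le\frac{d-1}2$. The Neumann condition is treated in \cite{HMSSZ} for $d\ge3$ and $p>2$. The difficulties of the case $d=2$ are discussed in \cite{HMSSZ,SSW}.

To apply Theorem~\ref{thB} one needs \eqref{local}. In geodesic normal coordinates write $g=d\rho^2+h(\rho,y)$, where $\rho$ is the distance to $\partial\Omega$. We call the boundary \emph{concave} if $\partial_\rho h\ge0$ at $\rho=0$, and \emph{strictly concave} if $\partial_\rho h>0$ there. The exterior of a convex body in Euclidean space is nontrapping and has concave boundary.

For strictly concave boundaries and $p>2$, Smith and Sogge \cite{SS95} proved \eqref{local} with the Dirichlet condition. M.~Blair \cite{Bl} proved it with the Neumann condition when moreover $\frac2p+\frac{d-1}q<\frac{d-1}2$, and stated the expectation that this restriction is superfluous. The endpoint $(2,\frac{2(d-1)}{d-3})$ does not follow from \cite{KT}, because for $d\ge4$ the dispersive estimate fails outside a ball \cite{IL}. Without strict concavity we know only of the smaller range of exponents in \cite{BSS}, valid for every boundary, and of particular geometries such as the cylinder \cite{II}.

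Our main result is:

\begin{theorem}\label{thmain}
Let $d\ge2$. Suppose that the geometry is nontrapping and that $\partial\Omega$ is concave or empty. Then, for either boundary condition, \eqref{global} holds for all admissible pairs. In particular this is so outside every smooth convex body.
\end{theorem}

It is the conjunction of two statements. The first removes the restrictions in Theorem~\ref{thB}, and the second proves its hypothesis.

\begin{theorem}\label{thtransfer}
Take any $d\ge2$, either boundary condition and a nontrapping geometry. If both pairs satisfy the local estimate, then \eqref{global} holds.
\end{theorem}

\begin{theorem}\label{thlocal}
If $\partial\Omega$ is concave or empty, then for either boundary condition every admissible pair satisfies the local estimate.
\end{theorem}

If the boundary is not concave, it has a strictly gliding point. O.~Ivanovici \cite{Iv} proved that the Dirichlet estimate then fails in finite time for $d\in\{2,3,4\}$, $\frac2p+\frac{d-1}q=\frac{d-1}2$ and $4<q<\infty$. So in these dimensions our hypothesis is the optimal one.

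\begin{corollary}
Take $d\le4$, the Dirichlet condition and a nontrapping geometry. Then \eqref{global} holds for all admissible pairs if and only if $\partial\Omega$ is concave or empty.
\end{corollary}

\begin{remark}
We do not know whether concavity is necessary for $d\ge5$ or for the Neumann condition. We also assume more smoothness than \cite{Bu03}. In Theorem~\ref{thtransfer} this extra smoothness serves only to quote the resolvent bound \eqref{res}.
\end{remark}

The proof of Theorem~\ref{thlocal} uses no diffractive parametrix. At frequency $\lambda$ we cut the solution at distance $\lambda^{-1/2}$ from the boundary. Inside this layer, a wave packet transform in the tangential variables leads to a Schr\"odinger equation on the half line with a repulsive linear potential, whose strength is the curvature along a boundary geodesic. We estimate this model uniformly in the strength.

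Several ideas are borrowed. The scheme of Section~\ref{se3} is that of \cite{SS00,Bu03}, and the slicing by hyperplanes in Lemma~\ref{lefree} comes from \cite{RV,IK}. Energy estimates in frequency dependent collars are the basis of \cite{Bl}. Wave packet transforms are used as in \cite{Sm,Ta}. Commuting with functions of the dilation generator goes back to Mourre \cite{Mo}; the choice of $\tanh$ appears in \cite{So} and is a bounded form of the complex scaling at the boundary of \cite{HL}. Incoming and outgoing decompositions were used to reach endpoint estimates, without boundary, in \cite{HZ}.

Sections~\ref{se2} and~\ref{se3} prove Theorem~\ref{thtransfer}. Section~\ref{se4} controls the errors caused by the cut, Section~\ref{se5} treats the model, and Section~\ref{se6} proves Theorem~\ref{thlocal}. Throughout, $D=-i\partial$, and $\|\cdot\|$ is the $L^2$ norm in all the variables present.

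\section{Square integrability of the local energy at every frequency}\label{se2}
In this section and the next the geometry is nontrapping. We say that $f$ \emph{has frequency $\lambda>0$} if $f=1_{[\lambda,2\lambda]}(P)f$. We set $\ell=\max(1,1/\lambda)$ and $\chi_\ell(x)=\chi(x/\ell)$. Letting the cutoff grow with the wavelength is what makes dimension two no different from the others.

\begin{proposition}\label{prled}
If $\chi\in C_0^\infty(\R^d)$ and $f$ has frequency $\lambda$, then
\[
\|\chi_\ell e^{itP}f\|_{L^2(\R\times\Omega)}\lesssim\ell^{1/2}\|f\|.
\]
\end{proposition}

\begin{proof}
It is enough to prove
\begin{equation}\label{res}
\|\chi_\ell(P^2-z)^{-1}\chi_\ell\|_{L^2\to L^2}\lesssim\ell/\lambda,\qquad \lambda^2\le\Re z\le4\lambda^2,\quad0<\Im z\le\ell^{-2}.
\end{equation}
Indeed, Stone's formula then gives $\|\chi_\ell1_I(P)\chi_\ell\|\lesssim\ell|I|$ for intervals $I\subset[\lambda,2\lambda]$, and Kato's theorem \cite[Theorem XIII.25]{RS} concludes. For $\lambda\ge\lambda_0$, with any fixed $\lambda_0>0$, \eqref{res} is the classical nontrapping estimate together with the limiting absorption principle \cite{MS,Va,Bu02}.

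Suppose that \eqref{res} fails along a sequence $\lambda_n\to0$. Dilate by $\lambda_n$, and let $\Delta_n$ be the resulting Laplacian on $\Omega_n=\lambda_n\Omega$. We obtain a ball $B$ centered at $0$, numbers $z_n\to z$ with $\Re z\in[1,4]$ and $\Im z_n>0$, and functions $v_n=(-\Delta_n-z_n)^{-1}f_n$ such that
\[
\operatorname{supp}f_n\subset B,\qquad\|f_n\|\to0,\qquad\|v_n\|_{L^2(3B\cap\Omega_n)}=1 .
\]
By Caccioppoli's inequality, $v_n$ is bounded in $H^1(2B\cap\Omega_n)$. There is an extension operator from $\Omega\cap B(0,R)$ to $B(0,R)$ which is bounded separately for the norms $\|v\|$ and $\|\nabla v\|$: subtract the mean before extending. Dilating it, we extend $v_n$ to a bounded sequence in $H^1(2B)$.

Take $\psi\in C_0^\infty(2B)$ equal to $1$ near $\overline B$. If $R_0$ is the free resolvent, then $(1-\psi)v_n=R_0(z_n)[\Delta,\psi]v_n$. By Rellich's theorem and the free limiting absorption principle, a subsequence converges weakly in $H^1_{loc}(\R^d)$ and strongly in $L^2_{loc}$ to some $v\ne0$, and
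\[
(1-\psi)v=R_0(z+i0)[\Delta,\psi]v .
\]
We have $(\Delta+z)v=0$ away from the origin. Since a point has zero $H^1$ capacity when $d\ge2$, this holds on $\R^d$. Hence the compactly supported function $\psi v$ equals $-R_0(z+i0)[\Delta,\psi]v$. Adding the two identities gives $v=0$, a contradiction.
\end{proof}

\section{From local to global estimates}\label{se3}
The heat kernel of $\Omega$ is bounded by $Ct^{-d/2}e^{-c|x-y|^2/t}$ for all $t>0$. This follows from the Nash inequality \cite{Da}, which $\Omega$ inherits from $\R^d$ by the extension just used. The spectral multiplier theorem \cite{DOS} then gives the following standard facts. For $\varphi\in C_0^\infty(0,\infty)$ and $1\le r\le q\le\infty$, the operator $\varphi(P/\lambda)$ maps $L^r$ to $L^q$ with norm $O(\lambda^{d/r-d/q})$ (Bernstein's inequality). The Littlewood--Paley inequalities for $P$ hold in $L^q$, $1<q<\infty$.

\begin{lemma}\label{lesum}
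Let $I$ be an interval, and let $w_\lambda(t)$, $\lambda\in2^{\mathbb Z}$, have $P$-spectrum in $[\lambda/2,4\lambda]$. Assume that $\|w_\lambda\|_{L^p(I;L^q)}\le C_{p,q}\lambda^{\gamma(p,q)}c_\lambda$ for all admissible pairs. Then for all admissible pairs
\[
\Big\|\sum w_\lambda\Big\|_{L^p(I;L^q)}^2\lesssim\sum\lambda^{2\gamma(p,q)}c_\lambda^2 .
\]
\end{lemma}

\begin{proof}
For $q<\infty$ use the Littlewood--Paley and Minkowski inequalities. For $q=\infty$ choose $\eta>0$ so small that the pairs $(p_\pm,\infty)$, $1/p_\pm=1/p\pm\eta$, are admissible. Set $W_\pm(t)=\sup_\lambda\lambda^{\pm\eta}\|w_\lambda(t)\|_{L^\infty}$. Then $\|W_\pm\|^2_{L^{p_\pm}}$ is bounded by the right hand side, and $\sum\|w_\lambda(t)\|_{L^\infty}\lesssim(W_+W_-)^{1/2}$. H\"older's inequality concludes.
\end{proof}

The next lemma replaces the use of the Christ--Kiselev theorem which forces $p>2$ in Theorem~\ref{thB}. Fix $\varphi\in C_0^\infty(\frac12,4)$ equal to $1$ near $[1,2]$.

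\begin{lemma}\label{lefree}
Let $w$ be a function on $\R^{1+d}$ with $\|w\|_{L^\infty L^2}\le1$, whose Fourier transform in $t$ is supported in $[\lambda,2\lambda]$. Suppose that $G=(\partial_t^2-\Delta)w$ is supported in $|x|\le C\ell$ and that $\|\partial_x^\alpha G\|\le C_\alpha\lambda^{1+|\alpha|}\ell^{-1/2}$ for all $\alpha$. Then $\|w\|_{L^pL^q}\lesssim\lambda^{\gamma(p,q)}$ for all admissible pairs.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma(p,q)$ and recall that $\lambda\ell\ge1$. On the spectrum of $(1-\varphi(|D|/\lambda))w$ we have $\big||\xi|^2-\tau^2\big|\gtrsim\lambda^2$. By Sobolev embedding, this part of $w$ has $L^pL^q$ norm $\lesssim\lambda^{\gamma+1/2}\lambda^{-1}\ell^{-1/2}\le\lambda^\gamma$.

To $\varphi(|D|/\lambda)w$ we apply Duhamel's formula, say for $t>0$. The Cauchy data are handled by the Minkowski estimate. We replace $G$ by $1_{t>0}G$ and make an angular partition of unity. Up to rotations and complex conjugation, it remains to bound $\lambda^{-1}(1_{t>0}K)*G$, where
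\[
K(t,x)=\int e^{i(x\cdot\xi-t|\xi|)}\varphi_1(\xi/\lambda)\,d\xi,\qquad \varphi_1\in C_0^\infty(\{\xi_1>|\xi|/2\}).
\]
Where $tx_1\le0$ the phase is nonstationary, and $|K|\lesssim\lambda^d\la\lambda(t,x)\ra^{-N}$. By Young's inequality, we may therefore replace $1_{t>0}K$ by $1_{x_1>0}K$ at the cost of $\lambda^{\gamma-3/2}\|G\|\lesssim\lambda^\gamma$. With $G_r=G|_{x_1=r}$,
\[
(1_{x_1>0}K)*G=\int1_{x_1>r}\;K*(G_r\,\delta_{x_1=r})\,dr .
\]
The function $K*(G_r\delta_{x_1=r})$ is a free wave. The Fourier transform of its datum is a constant times $\varphi_1(\xi/\lambda)e^{-ir\xi_1}\widehat G_r(-|\xi|,\xi')$. The map $\xi\mapsto(|\xi|,\xi')$ is injective on the cone, with Jacobian at least $1/2$, so the datum has norm $\lesssim\|G_r\|$. The Minkowski estimate now gives the bound
$\lambda^{\gamma-1}\int\|G_r\|\,dr\lesssim\lambda^{\gamma-1}\ell^{1/2}\|G\|\lesssim\lambda^\gamma$.
\end{proof}

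\begin{proof}[Proof of Theorem~\ref{thtransfer}]
For $F=0$ it suffices to consider a finite sum $u=\sum u_\lambda$ over $\lambda\in2^{\mathbb Z}$, where $u_\lambda=e^{itP}f_\lambda$ and $f_\lambda=1_{[\lambda,2\lambda)}(P)f$. Take $\chi\in C_0^\infty$ equal to $1$ on $B(0,2R)$, and write $u_\lambda=v_\lambda+w_\lambda$ with
\[
v_\lambda=\varphi(P/\lambda)\chi_\ell u_\lambda,\qquad w_\lambda=\varphi(P/\lambda)(1-\chi_\ell)u_\lambda .
\]
Proposition~\ref{prled}, applied to the functions $P^{2k}f_\lambda$, and interior elliptic regularity give
\begin{equation}\label{comm}
\|\partial_x^\alpha[\Delta,\chi_\ell]u_\lambda\|\lesssim\lambda^{1+|\alpha|}\ell^{-1/2}\|f_\lambda\| .
\end{equation}
Thus Lemma~\ref{lefree} applies to $(1-\chi_\ell)u_\lambda$, and $\|w_\lambda\|_{L^pL^q}\lesssim\lambda^{\gamma(p,q)}\|f_\lambda\|$ for all admissible pairs. For $\lambda\le1$, Proposition~\ref{prled} and conservation of the $L^2$ norm give $\|\chi_\ell u_\lambda\|_{L^pL^2}\lesssim\lambda^{-1/p}\|f_\lambda\|$. By Bernstein's inequality $v_\lambda$ then obeys the same bound as $w_\lambda$. Lemma~\ref{lesum} sums all these terms.

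There remains $v=\sum_{\lambda>1}v_\lambda$. By Proposition~\ref{prled}, \eqref{comm} and almost orthogonality, the function
\[
e(t)=\|v(t)\|^2_{\cH^\gamma}+\|\partial_tv(t)\|^2_{\cH^{\gamma-1}}+\|(\partial_t^2-\Delta_g)v(t)\|^2_{\cH^{\gamma-1}}
\]
has integral $\lesssim\|f\|_{\dot\cH^\gamma}^2$. Use \eqref{local} and Duhamel's formula, and average over the initial time. This gives $\|v\|^2_{L^p([n,n+1];L^q)}\lesssim\int_{n-1}^{n+1}e$. As $p\ge2$, we can sum over $n\in\mathbb Z$.

For $F\ne0$, the homogeneous estimate for $(p,q)$ and the dual of the one for $(\tilde p,\tilde q)$ show that $F\mapsto\int_\R P^{-1}\sin((t-s)P)F(s)\,ds$ maps $L^{\tilde p'}L^{\tilde q'}$ to $L^pL^q$. By \cite{CK} the integral may be restricted to $s<t$, provided that $\tilde p'<p$. This condition always holds. Indeed $\gamma(2,q)\ge\frac{d+1}{2(d-1)}>\frac12$ for admissible $(2,q)$, so $p=\tilde p=2$ is incompatible with $\gamma(p,q)+\gamma(\tilde p,\tilde q)=1$.
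\end{proof}

\section{Waves crossing a thin layer}\label{se4}
From now on $\lambda$ is large, $x$ is a real variable, and $z=(t,y)\in\R\times\R^{d-1}$ has dual variable $\zeta=(\tau,\eta)$. We fix $2<q<\infty$ and $p\ge2$ with
\begin{equation}\label{sharp}
\kappa=\frac12\Big(\frac12-\frac1q\Big),\qquad\frac1p=(d-1)\kappa,
\end{equation}
so that $\gamma(p,q)=(d+1)\kappa$. We put $\Lambda=\lambda^{d\kappa}$, $S=L^p_tL^q_{x,y}$ and $S'=L^{p'}_tL^{q'}_{x,y}$.

Let $(h^{ij}(\rho,y))$ be smooth and positive definite on $\R^d$, constant outside a compact set, with $(\partial_\rho h^{ij}(0,y))\le0$. In the variable $x=\lambda^{1/2}\rho$, the wave operator divided by $\lambda$ is
\[
\cL=D_x^2+L(x),\qquad L(x)=\lambda^{-1}\Big(\sum D_{y_i}h^{ij}(\lambda^{-1/2}x,y)D_{y_j}-D_t^2\Big).
\]
It is self-adjoint on $L^2(\R^{1+d})$. A function is \emph{localized} if its Fourier transform in $z$ is supported in $\{C^{-1}\lambda\le\tau\le C\lambda,\ |\eta|\le C\lambda\}$, for some $C$ independent of $\lambda$. On localized functions, in the sense of quadratic forms,
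\begin{equation}\label{hypL}
L'(0)\le0,\qquad\|L''(x)\|\le C_0 .
\end{equation}
We write $\|\cdot\|_\sigma$ for the norm which is $H^\sigma$ in $x$ and $L^2$ in the other variables, and
\[
\|G\|_*=\inf\big\{\|G^0\|+\|G^1\|_{-1/2}:\ G=G^0+G^1,\ \operatorname{supp}G^1\subset\{|x|\le5\}\big\}.
\]

The Strichartz estimates without boundary will be used in the following form.

\begin{proposition}[\cite{MSS,KT,Ta}]\label{prknown}
Let $(a^{ij})$ be a smooth metric on $\R^n$, $n\ge1$, constant outside a compact set, and let $1/r=(n-1)\kappa\le1/2$. Suppose that $v$ and $F_2$ have space-time spectrum in $\{C^{-1}\lambda\le\tau\le C\lambda,\ |\xi|\le C\lambda\}$, and that $\lambda^{-1}(\sum D_ia^{ij}D_j-D_t^2)v=F_0+F_1+F_2$ on $\R^{1+n}$. Then
\[
\|v\|_{L^rL^q}\lesssim\lambda^{(n+1)\kappa}\big(\|v\|+\|F_0\|+\|F_1\|_{L^1L^2}\big)+\lambda^{2(n+1)\kappa}\|F_2\|_{L^{r'}L^{q'}} .
\]
\end{proposition}

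For $|\xi|\approx\lambda$ this is the usual estimate on unit time intervals, summed in $\ell^2$. For $n=1$ it is the energy inequality combined with Bernstein's inequality. For $|\xi|\ll\lambda$ the operator is elliptic and Bernstein's inequality suffices. When $n=d$ and the variable $x$ is used, $\lambda^{(d+1)\kappa}$ becomes $\Lambda$.

A cutoff in $x$ produces a source in $H^{-1/2}$. We now show that such sources are harmless. The reason is that a ray crosses a layer $|x|\le C$ only a bounded number of times per unit time.

\begin{lemma}\label{lecross}
Let $L(x)$ be any family of symmetric operators on a Hilbert space which satisfies \eqref{hypL}, and let $\cL=D_x^2+L(x)$. Let $x_0\in\R$ and $\chi\in C_0^\infty((x_0,\infty);\R)$. There is a pseudodifferential operator $\Gamma$ in $x$, with symbol in $S^0_{1,0}$ and kernel supported in $(x_0,\infty)^2$, such that for smooth rapidly decreasing $v$
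\begin{equation}\label{cross1}
\|\chi v\|_{1/2}^2\lesssim\|v\|^2+|\la\cL v,\Gamma v\ra| .
\end{equation}
Moreover
\begin{equation}\label{cross2}
\|\chi v\|_{1/2}\lesssim\|v\|+\|\cL v\|_* .
\end{equation}
The operator $\Gamma$ and the constants depend only on $\chi$, $x_0$ and $C_0$.
\end{lemma}

\begin{proof}
Let $T_1$ be the isometry
\[
T_1v(x,\xi)=c\int e^{-i\xi(x'-x)-(x'-x)^2/2}v(x')\,dx' .
\]
Take a smooth nondecreasing $\theta\ge0$, supported in $(x_0,\infty)$ and constant for large $x$, with $(\theta^2)'\ge\chi^2$. Set
\[
\Gamma=\theta\,T_1^*\sigma T_1\,\theta,\qquad\sigma(x,\xi)=\xi(1+x^2+\xi^2)^{-1/2}.
\]
The Weyl symbol of $T_1^*\sigma T_1$ is $\sigma$ convolved with a Gaussian. So the symbol of $\Gamma$ is $\theta^2\sigma$ modulo $S^{-1}_{1,0}$. Since $\partial_x\sigma\in S^{-1}_{1,0}$, the symbol of $\frac i2[D_x^2,\Gamma]$ is $(\theta^2)'\la\xi\ra$ modulo $S^0_{1,0}$. The sharp G\aa rding inequality gives
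\[
\Im\la D_x^2v,\Gamma v\ra\ge\|\chi v\|_{1/2}^2-C\|v\|^2 .
\]
Let $V=T_1\theta v$. By Taylor's formula and Plancherel's theorem in $\xi$,
\[
T_1(L\theta v)=L(x)V+iL'(x)\partial_\xi V+O_{L^2}(\|v\|).
\]
Integrating by parts in $\xi$, we get
\[
\Im\la Lv,\Gamma v\ra=-\frac12\iint\partial_\xi\sigma\,\la L'(x)V,V\ra\,dx\,d\xi+O(\|v\|^2).
\]
This is at least $-C\|v\|^2$, because $L'(x)\le C_0|x|$ and $0\le\partial_\xi\sigma\le1/|x|$. Thus \eqref{cross1} holds.

For \eqref{cross2} we may assume that $\chi=1$ near $[-5,5]$. Since $\|\chi\Gamma v\|_{1/2}\lesssim\|\chi v\|_{1/2}+\|v\|$, we have $|\la\cL v,\Gamma v\ra|\lesssim\|\cL v\|_*(\|\chi v\|_{1/2}+\|v\|)$, and \eqref{cross1} concludes.
\end{proof}

The operator $\Gamma$ is bounded on $L^q(\R_x)$, hence on $S$. This is what allows $p=2$ in the next statement, where $\cL$ is again the rescaled wave operator.

\begin{proposition}\label{prlayer}
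If $v\in L^2(\R^{1+d})$ is localized, then $\|v\|_S\lesssim\Lambda(\|v\|+\|\cL v\|_*)$.
\end{proposition}

\begin{proof}
Normalize by $\|v\|+\|\cL v\|_*=1$. Let $\Psi=\psi(D_z/\lambda)\psi_1(D_x/K\lambda^{1/2})$. Here $\psi\in C_0^\infty(\{\tau>0\})$ is real and $\psi(D_z/\lambda)v=v$, $\psi_1\in C_0^\infty$ is real and equal to $1$ on $[-1,1]$, and $K$ is a large constant. Let $\widetilde\Psi$ be of the same type, with $\widetilde\Psi\Psi=\Psi$. The commutators of $\cL$ with $\Psi$ and $\widetilde\Psi$ are uniformly bounded on $L^2$.

The function $v_1=(1-\Psi)v$ satisfies $\|\cL v_1\|_{-1/2}\lesssim1$ and
\[
\|Lv_1\|_{-1/2}\le C\lambda\|v_1\|_{-1/2}\le CK^{-2}\|D_x^2v_1\|_{-1/2}.
\]
Hence $\|v_1\|_{3/2}\lesssim1$. Bernstein's inequality in $z$ and Sobolev embedding in $x$ give $\|v_1\|_S\lesssim\lambda^{1/2+(d-1)\kappa}\|v_1\|_{2\kappa}\lesssim\Lambda\lambda^{-1/4}$.

We estimate $\Psi v$ by duality. Let $F$ be a Schwartz function with $\|F\|_{S'}=1$. Put $w_0=(\cL-i)^{-1}\Psi F$ and $w=\widetilde\Psi w_0$. Then $\cL w=\Psi F+O_{L^2}(\|w_0\|)$. We have
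\[
\|w_0\|^2=|\Im\la\Psi F,w\ra|\lesssim\|w\|_S,\qquad\|w\|_S\lesssim\Lambda\|w_0\|+\Lambda^2,
\]
the second bound by Proposition~\ref{prknown}. So $\|w_0\|\lesssim\Lambda$ and $\|w\|_S\lesssim\Lambda^2$. By density \eqref{cross1} applies to $w$. Taking $\chi=1$ near $[-5,5]$, we obtain
\[
\|\chi w\|_{1/2}^2\lesssim\|w_0\|^2+\|\Gamma w\|_S\lesssim\Lambda^2 .
\]
Therefore $|\la\Psi v,F\ra|\le|\la\cL v,w\ra|+C\|w_0\|\lesssim\Lambda$.
\end{proof}

We also need an estimate in the tangential variables alone.

\begin{lemma}\label{letang}
If $v(z)$ is localized and $\nu\ge1$, then
\[
\|v\|_{L^p_tL^q_y}\lesssim\Lambda\nu^{-\kappa}\big(\nu^{1/2}\|v\|+\nu^{-1/2}\|L(0)v\|\big).
\]
\end{lemma}

\begin{proof}
For $\nu\ge\lambda$ this follows from Bernstein's inequality, whose constant is $\Lambda\lambda^{1/2-\kappa}$. Let $\nu\le\lambda$. Take a Schwartz function $\psi$ with $|\psi|\ge1$ on $[0,1]$ and with $\widehat\psi$ supported so near $0$ that the functions $v_n=\psi(\nu t-n)v$ are localized. By the Cauchy--Schwarz inequality in $t$, and since $\|\partial_tv\|\lesssim\lambda\|v\|$,
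\[
\sum_n\big(\|v_n\|^2+\|L(0)v_n\|_{L^1L^2}^2\big)\lesssim\nu\|v\|^2+\nu^{-1}\|L(0)v\|^2 .
\]
Apply Proposition~\ref{prknown} to $v_n$ in dimension $d-1$. The constant is $\Lambda$, and $1/r=1/p-\kappa$. H\"older's inequality on $[n/\nu,(n+1)/\nu]$ gives the factor $\nu^{-\kappa}$. We then sum over $n$, using $p\ge2$.
\end{proof}

\section{A one dimensional model}\label{se5}
On $\R^2_{s,x}$ consider
\[
\cL_a=D_s+D_x^2-a(s)x,
\]
where $a\ge1$ is smooth and bounded together with its derivatives. \emph{No constant in this section depends on $a$.} Lemma~\ref{lecross} applies to $\cL_a$, with $C_0=0$.

Let $A=\frac1i(x\partial_x+\frac12)$, so that $e^{i\sigma A}v(x)=e^{\sigma/2}v(e^\sigma x)$. It is self-adjoint on $L^2(\R)$ and on $L^2(\R_+)$. Let $f$ be holomorphic, with polynomial growth, in the strip $|\Im\mu|\le3$. Writing $f(A)$ as a superposition of dilations, we get for Schwartz functions $v$ and $0\le\nu\le1$
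\begin{equation}\label{calc}
\begin{gathered}
\partial_xf(A)v=f(A-i)\partial_xv,\qquad|x|^\nu f(A)v=f(A+i\nu)|x|^\nu v,\\
(f(A)v)(0)=f(-i/2)\,v(0).
\end{gathered}
\end{equation}
We shall use
\[
m(\mu)=\frac1{\cosh\beta\mu},\qquad t_b(\mu)=\tanh\beta(\mu-b),\qquad\beta=\frac\pi{20},\quad b\in\R .
\]
For real $\mu$ we have $|m(\mu+ic)|\approx m(\mu)$ if $|c|\le3$, and
\begin{equation}\label{sign}
-\Im t_b(\mu-i)\approx\Im t_b(\mu+i/2)\approx m(\mu-b)^2 .
\end{equation}
By \eqref{calc}, duality and interpolation, $m(A)$ and $t_0(A)$ are bounded on $H^{\pm1/2}(\R)$.

We begin with solutions on the whole line. The commutator of the potential with $t_0(A)$ has the wrong sign for $x<0$. A maximal function argument compensates for this.

\begin{lemma}\label{letrace}
For $v\in\mathcal S(\R^2)$ and $\tilde v=m(A)v$,
\[
\iint\big(|\partial_x\tilde v|^2+a(s)|x||\tilde v|^2\big)\,dx\,ds\lesssim\|v\|_{1/2}^2+\|\cL_av\|_{-1/2}^2 .
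\]
\end{lemma}

\begin{proof}
Let $G=\cL_av$, and let $\cN^2$ be the right hand side. Set
\[
N(s)=\int|\partial_x\tilde v|^2dx,\qquad K(s)=a(s)\int|x||\tilde v|^2dx .
\]
Computing $\Im\la G,t_0(A)v\ra$ by means of \eqref{calc} and \eqref{sign} gives
\begin{equation}\label{NK}
\int N\lesssim\int K+\cN^2 .
\end{equation}

\emph{Step 1: the Fourier side.} Let $\alpha(s)=\int_0^sa$ and $f(s,k)=\widehat v(s,\alpha(s)-k)$, the Fourier transform being taken in $x$. The equation becomes
\begin{equation}\label{ode}
\partial_sf=-i(\alpha(s)-k)^2f+i\widehat G(s,\alpha(s)-k).
\end{equation}
Hence $F(k)=\sup_s|f(s,k)|$ satisfies $\|F\|^2\le2\iint|\widehat v||\widehat G|\lesssim\cN^2$.

The Fourier transform of $m$ is explicit, and gives $\tilde v(s,x)=\int_0^\infty\vartheta(r)v(s,rx)\,dr$ with $\vartheta(r)=\beta^{-1}r^{-1/2}(r^{10}+r^{-10})^{-1}$. Thus $\tilde v(s,x)=(Wf(s,\cdot))(\alpha(s),x)$, where
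\[
W\phi(\alpha,x)=\int\check\vartheta(x(\alpha-k))\phi(k)\,dk,\qquad\check\vartheta(\xi)=\frac1{2\pi}\int_0^\infty e^{ir\xi}\vartheta(r)\,dr .
\]
We have $|\check\vartheta(\xi)|\lesssim\la\xi\ra^{-3}$. Since $\int\vartheta^2dr/r<\infty$, Plancherel's theorem in $\alpha$ gives
\begin{equation}\label{sq}
\iint|W\phi|^2|x|\,dx\,d\alpha\lesssim\|\phi\|^2 .
\end{equation}

Divide $\R_s$ into consecutive intervals $I$ such that $J=\alpha(I)$ satisfies $|I||J|^2=1$. Put $\delta=|I|^{1/2}=|J|^{-1}$. As $a\ge1$, we have $\delta\le1$. With $\cM$ the Hardy--Littlewood maximal operator, let
\[
\cN_I^2=\int_J(\cM F)^2+\int_I\big(\|v(s)\|_{1/2}^2+\|G(s)\|_{-1/2}^2\big)ds .
\]
Then $\sum\cN_I^2\lesssim\cN^2$. We claim that for $0<\varepsilon<1$
\begin{equation}\label{claim}
\int_IK=\int_J\int|\tilde v|^2|x|\,dx\,d\alpha\le C\varepsilon\int_I(N+K)+C_\varepsilon\cN_I^2 .
\end{equation}
The lemma follows from this by summing over $I$, using \eqref{NK}, and taking $\varepsilon$ small.

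\emph{Step 2: the region $|x|\ge\varepsilon\delta$.} Split $f=1_J(k)f+1_{J^c}(k)f$. Write $1_Jf(s)$ as its value at the left endpoint of $I$ plus the integral of its derivative. By Minkowski's inequality, \eqref{sq} and \eqref{ode}, its contribution to the norm of $\tilde v$ in $L^2(J\times\R,|x|\,dx\,d\alpha)$ is at most a constant times
\[
\|F\|_{L^2(J)}+\int_I\|\partial_sf\|_{L^2(J)}ds\lesssim(1+|I||J|^2)\|F\|_{L^2(J)}+|J|^{1/2}\int_I\|G(s)\|_{-1/2}\,ds .
\]
This is $O(\cN_I)$, since $|I||J|=\delta\le1$.

For the second part we take the norm in $x$ first. The norm of $\check\vartheta(x\xi)$ in $L^2(\{|x|\ge\varepsilon\delta\},|x|\,dx)$ is at most $C_\varepsilon|\xi|^{-1}\la\delta\xi\ra^{-2}$. So it suffices to bound, in $L^2(J)$, the function
\[
\alpha\longmapsto\int_{J^c}\frac{F(k)\,dk}{|\alpha-k|\la\delta(\alpha-k)\ra^2}.
\]
The points $k$ at distance at least $|J|$ from $J$ contribute $O(\cM F(\alpha))$. Let $\alpha_+$ be the right endpoint of $J$, and write $\alpha=\alpha_+-r$. The remaining points to the right of $J$ contribute at most
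\[
\int_0^{|J|}\frac{F(\alpha_++r')}{r+r'}\,dr'\lesssim\int_r^{2|J|}\!\!\int_0^hF(\alpha_++r')\,dr'\,\frac{dh}{h^2}\lesssim\int_r^{2|J|}\cM F(\alpha_+-h/2)\,\frac{dh}h .
\]
By Hardy's inequality this has norm $\lesssim\|\cM F\|_{L^2(J)}$. The left side of $J$ is symmetric.

\emph{Step 3: the region $|x|\le\varepsilon\delta$.} Take $\chi\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
\[
\chi_*=\chi(x/\varepsilon\delta),\qquad E(s)=\|\chi_*\tilde v(s)\|^2,\qquad Y(s)=(\varepsilon\delta)^{-2}\int_{|x|\le2\varepsilon\delta}|\tilde v|^2dx .
\]
This region contributes at most $\varepsilon\delta|J|\sup_IE=\varepsilon\sup_IE$ to \eqref{claim}. For $s\in I$, the formula for $W$ gives $|\tilde v(s,\varepsilon\delta)|\lesssim(\varepsilon\delta)^{-1}\inf_J\cM F$. By Poincar\'e's inequality, $Y\lesssim N+(\varepsilon\delta)^{-3}\inf_J(\cM F)^2$. As $|I|\delta^{-3}=|J|$, we obtain
\[
\int_IY\lesssim\int_IN+\varepsilon^{-3}\cN_I^2 .
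\]
By \eqref{calc},
\[
\partial_s\tilde v=i\partial_xm(A+i)\partial_xv+ia\operatorname{sgn}(x)|x|^{1/2}m(A-i/2)|x|^{1/2}v+im(A)G .
\]
Pair this with $\chi_*^2\tilde v$, whose squared $H^1$ norm is $O(N+Y)$. The result is $|E'|\lesssim N+K+Y+\|G(s)\|_{-1/2}^2$. Since also $E\lesssim|I|\,Y$,
\[
\sup_IE\le\frac1{|I|}\int_IE+\int_I|E'|\lesssim\int_I(N+K)+\varepsilon^{-3}\cN_I^2 .
\]
This proves \eqref{claim}.
\end{proof}

We turn to the half line. Fix a Schwartz function $\phi$ of integral $1$ whose Fourier transform is supported in $[-\log2,\log2]$. Define the incoming and outgoing cutoffs by
\[
\Pi_-=\varpi(A),\qquad\Pi_+=1-\Pi_-,\qquad\varpi(\mu)=\int_\mu^\infty\phi .
\]
The value $\Pi_\pm v(x)$ depends only on the restriction of $v$ to $[x/2,2x]$. After conjugation by $x^{1/q}$, $\Pi_-$ is the Fourier multiplier $\varpi(\mu-2i\kappa)$ in the variable $\log x$. So $\Pi_\pm$ are bounded on $L^q(\R_+)$, by Mikhlin's theorem.

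\begin{proposition}\label{prmodel}
Let $u,G_\pm^0,G^1\in\mathcal S(\R^2)$, with $u$ supported in $x\le2$ and $G^1$ in $1\le x\le2$. Assume that $u$ or $\partial_xu$ vanishes identically at $x=0$, and that $(\cL_a\mp i)u=G^0_\pm+G^1$ for $x>0$. Put
\[
\cN=\|1_{x>0}u\|+\|G_+^0\|+\|G_-^0\|+\|G^1\|_{-1/2},\qquad M(s,x)=x^{-2}+a(s)x .
\]
Then
\[
u=\Pi_-V_++\Pi_+V_-+r\qquad\text{for }0<x<2,
\]
where $V_\pm\in\mathcal S(\R^2)$ are supported in $|x|\le5$, $r$ is defined for $x>0$, and
\begin{gather}
\|V_\pm\|+\|\cL_aV_\pm\|_{-1/2}+\|r\|\lesssim\cN,\label{estV}\\
\iint_{x>0}\big(M|x\partial_xr|^2+M^{-1}|x\partial_x\partial_sr|^2\big)dx\,ds\lesssim\cN^2 .\label{estr}
\end{gather}
\end{proposition}

\begin{proof}
Let $v_\pm=(\cL_a\mp i)^{-1}(G_\pm^0+G^1)$ on the whole plane. Solving the equation as in \eqref{ode} shows that these are Schwartz functions. Take $\chi\in C_0^\infty(-5,5)$ equal to $1$ on $[-4,4]$, and set
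\[
V_\pm=\chi v_\pm,\qquad w_\pm=(u-v_\pm)|_{x>0},\qquad r=\Pi_-w_++\Pi_+w_- .
\]
The decomposition of $u$ follows from the support property of $\Pi_\pm$. We treat the sign $+$ and drop the index. The other sign is symmetric, with $1+t_b$ in place of $1-t_b$ below.

By \eqref{cross2}, $\|v\|^2=|\Im\la G^0+G^1,v\ra|\lesssim\cN(\|v\|+\cN)$. So $\|v\|\lesssim\cN$, and $\|\chi_1v\|_{1/2}\lesssim\cN$ for every fixed $\chi_1\in C_0^\infty(\R)$. This gives \eqref{estV}, together with $\|V\|_{1/2}\lesssim\cN$.

In the rest of the proof, norms and scalar products are taken over $x>0$. For a Schwartz function $f$ let $B(f)=\int\partial_xf(s,0)\overline{f(s,0)}\,ds$. Integration by parts, \eqref{calc} and \eqref{sign} give
\begin{equation}\label{id}
\begin{gathered}
\Im\la\cL_af,f\ra=\Im B(f),\\
\Im\la\cL_af,t_b(A)f\ra=Q_b(f)+\Im\big(t_b(i/2)B(f)\big),
\end{gathered}
\end{equation}
where
\[
Q_b(f)\approx\|m(A-b)\partial_xf\|^2+\|m(A-b)\sqrt{ax}\,f\|^2 .
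\]

We first show that $|B(w)|\lesssim\cN^2$. Since $\cL_aw=iw$, we have $\Im B(w)=\|w\|^2\lesssim\cN^2$. For the real part, note that $t_0(A)$ is a pseudodifferential operator of order $0$ on $x>0$. Hence, for $\chi_1\in C_0^\infty(0,\infty)$,
\begin{equation}\label{pl}
\|\chi_1t_0(A)f\|_{1/2}\lesssim\|\chi_1f\|_{1/2}+\|f\| .
\end{equation}
From \eqref{cross1} with $x_0>0$ we get $\|\chi_1u\|_{1/2}\lesssim\cN$, as in the proof of \eqref{cross2}. The boundary condition gives $B(u)=0$. So \eqref{id} and \eqref{pl} yield $Q_0(u)\lesssim\cN^2$. Lemma~\ref{letrace} yields $Q_0(V)\lesssim\cN^2$. Thus $\chi w=u-V$ satisfies $Q_0(\chi w)\lesssim\cN^2$. Moreover $\cL_a(\chi w)=i\chi w-[D_x^2,\chi]v$, so \eqref{pl} gives $|\la\cL_a(\chi w),t_0(A)\chi w\ra|\lesssim\cN^2$. Now $t_0(i/2)=i\tan(\beta/2)$ and $B(\chi w)=B(w)$. Therefore \eqref{id} gives $|\Re B(w)|\lesssim\cN^2$.

Next subtract the two identities \eqref{id} for $f=w$:
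\[
Q_b(w)+\la w,(1-t_b(A))w\ra=\Im\big((1-t_b(i/2))B(w)\big).
\]
Both terms on the left are nonnegative, and $|1-t_b(i/2)|\lesssim\min(1,e^{2\beta b})$. Summing over $b\in\mathbb Z$, we find that
\begin{equation}\label{inc}
\|n(A)\partial_xw\|+\|n(A)\sqrt{ax}\,w\|\lesssim\cN
\end{equation}
for every continuous function $n(\mu)$ which has polynomial growth as $\mu\to-\infty$ and decays rapidly as $\mu\to+\infty$.

Let $f=x\partial_x\Pi_-w=n(A)w$, where $n(\mu)=(i\mu-\frac12)\varpi(\mu)$. By \eqref{calc},
\[
x^{-1}f=\varpi(A-i)\partial_xw,\qquad\sqrt{ax}\,f=n(A+i/2)\sqrt{ax}\,w .
\]
Since $\partial_sw=i\partial_x^2w+iaxw-w$, we also have
\[
\partial_sf=ix^{-1}n(A+i)(iA-\tfrac12)\partial_xw+i\sqrt{ax}\,n(A-i/2)\sqrt{ax}\,w-f .
\]
All these functions of $A$ are allowed in \eqref{inc}, and $M\ge1$. This proves \eqref{estr}.
\end{proof}

\section{From the model to local Strichartz estimates}\label{se6}
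We now prove Theorem~\ref{thlocal}. By Bernstein's inequality and Lemma~\ref{lesum}, which do not use the nontrapping hypothesis, it suffices to show that
\begin{equation}\label{goal}
\|e^{itP}f\|_{L^p([0,1];L^q)}\lesssim\lambda^{\gamma},\qquad\gamma=(d+1)\kappa,
\end{equation}
when $\|f\|=1$, $f$ has large frequency $\lambda$, and $(p,q)$ satisfies \eqref{sharp}.

\emph{Step 1: localization.} Multiply $e^{itP}f$ by a smooth cutoff to a bounded time interval and to a small chart of boundary normal coordinates. Choose the cutoff independent of $\rho$ near $\rho=0$. The product $U_1$ satisfies the boundary condition, and $\|U_1\|_{H^k}\lesssim\lambda^k$ for all $k$ by elliptic regularity. Extend the inverse metric $h^{ij}$ smoothly across $\rho=0$. Glue it to $\delta^{ij}$ with a larger cutoff, also independent of $\rho$ near $0$. By concavity, $h^{ij}$ then satisfies the assumptions of Section~\ref{se4}. With $\Box=D_\rho^2+\sum D_ih^{ij}D_j-D_t^2$, we have $\|\Box U_1\|\lesssim\lambda$ on $\rho>0$.

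The function $(1-\varphi(D_t/\lambda))U_1$ is $O(\lambda^{-\infty})$ in every Sobolev space. Let $U_2=\varphi(D_t/\lambda)(1-\psi(D_y/K\lambda))U_1$, where $\psi\in C_0^\infty$ equals $1$ on the unit ball. Then $\|\Box U_2\|\lesssim\lambda$. For $K$ large, integration by parts gives $\la\Box U_2,U_2\ra\ge\lambda^2\|U_2\|^2$. So $\|U_2\|\lesssim\lambda^{-1}$. Interpolating with $\|U_2\|_{H^k}\lesssim\lambda^k$ for large $k$, we get $\|U_2\|_{L^pL^q}\lesssim\|U_2\|_{H^{\gamma+3/4}}\lesssim\lambda^\gamma$.

The same reduction, followed by Proposition~\ref{prknown}, proves \eqref{goal} away from the boundary. Near the boundary we are left with
\[
U=\lambda^{-1/4}\varphi(D_t/\lambda)\psi(D_y/K\lambda)U_1,
\]
regarded as a function of $z$ and $x=\lambda^{1/2}\rho\ge0$. It is smooth, rapidly decreasing and localized. It satisfies the boundary condition, and $\|U\|+\|\cL U\|\lesssim1$. We must show that $\|U\|_S\lesssim\Lambda$.

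\emph{Step 2: outside the layer.} Take $\chi_0\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Inequality \eqref{cross1} with $x_0=1/2$ gives
\begin{equation}\label{cut}
\|1_{x>0}[D_x^2,\chi_0]U\|_{-1/2}\lesssim1 .
\end{equation}
So Proposition~\ref{prlayer} applies to $(1-\chi_0)U$, extended by zero, and $\|(1-\chi_0)U\|_S\lesssim\Lambda$.

\emph{Step 3: wave packets along the boundary.} Let $e$ be a real even Schwartz function on $\R^d$, with $\|e\|=1$ and $\widehat e$ compactly supported. The operator
\[
Tw(z,\zeta)=(2\pi)^{-d/2}\lambda^{d/4}\int e^{-i\zeta\cdot(z'-z)}e\big(\lambda^{1/2}(z'-z)\big)w(z')\,dz'
\]
is an isometry into $L^2(dz\,d\zeta)$. For $C_1$ large, $TU$ is supported in
\[
Z=\Big\{\lambda/4\le\tau\le8\lambda,\ \sum h^{ij}(0,y)\eta_i\eta_j\le C_1\lambda^2\Big\}.
\]
We regard $T$ as a map into $L^2(Z)$. Then $T^*TU=U$, and the range of $T^*$ consists of localized functions. Put
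\[
l=\lambda^{-1}\Big(\sum h^{ij}(0,y)\eta_i\eta_j-\tau^2\Big),\qquad a=1-\lambda^{-3/2}\sum\partial_\rho h^{ij}(0,y)\eta_i\eta_j\ge1 .
\]
If $H_l$ is the Hamilton field of $l$, then
\begin{equation}\label{inter}
TL(x)=\big(\tfrac1iH_l-l-ax\big)T+O_{L^2\to L^2(Z)}(1)\qquad\text{for }|x|\le5 .
\end{equation}
To see this, move $L(x)$ onto the packet centered at $(z,\zeta)$. There $z'-z$ has size $\lambda^{-1/2}$ and $D_{z'}-\zeta$ has size $\lambda^{1/2}$. By Taylor's formula, $L(x)$ differs from
\[
l+\partial_\zeta l\cdot(D_{z'}-\zeta)+\partial_zl\cdot(z'-z)-ax
\]
by an operator which replaces $e$ by a window $e_{z,\zeta,x}$ lying in a bounded subset of $\mathcal S$. A transform $E$ with such windows is bounded on $L^2$. Indeed, the kernel of $EE^*$ is $O\big((1+\lambda^{1/2}|z-z'|+\lambda^{-1/2}|\zeta-\zeta'|)^{-N}\big)$, and Schur's test applies. Finally, $T$ turns $D_{z'}$ into $D_z$ and $z'-z$ into $-D_\zeta$, while $\zeta\cdot\partial_\zeta l=2l$. This gives \eqref{inter}.

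The flow of $H_l$ preserves $Z$, $l$ and Lebesgue measure, and $\dot t=-2\tau/\lambda$ is constant on each orbit. So we may use coordinates $(s,\omega)\in\R\times(Z\cap\{t=0\})$ on $Z$, in which $H_l=\partial_s$ and the measure is a product $ds\,d\omega$. Set $\cT=e^{-isl}T$. For $|x|\le5$, \eqref{inter} and its adjoint read
\begin{equation}\label{inter2}
\cT\cL=\cL_a\cT+O(1),\qquad\cL\cT^*=\cT^*\cL_a+O(1),\qquad L(0)\cT^*=\cT^*D_s+O(1).
\end{equation}
Here $a=a(s,\omega)$, and $\omega$ is only a parameter.

\emph{Step 4: inside the layer.} Extend $U$ smoothly to $x<0$, as a Schwartz function, and let $u=\cT\chi_0U$. Set
\[
G^1=1_{x>0}\cT[D_x^2,\chi_0]U,\qquad G_\pm^0=\theta(x)(\cL_a\mp i)u-G^1,
\]
where $0\le\theta\le1$ is smooth, equals $1$ for $x\ge0$ and vanishes for $x\le-\varepsilon$. We take $\varepsilon$ so small, depending on $U$ and $\lambda$, that $\|1_{x<0}G^0_\pm\|\le1$. For each $\omega$ we apply Proposition~\ref{prmodel}; the explicit formulas in its proof are measurable in $\omega$. By \eqref{cut} and \eqref{inter2}, $\int\cN^2d\omega\lesssim1$. Since $\cT^*$ commutes with operators in $x$,
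\[
\chi_0U=\Pi_-\cT^*V_++\Pi_+\cT^*V_-+\cT^*r\qquad\text{for }0<x<2 .
\]
By \eqref{estV} and \eqref{inter2}, $\|\cT^*V_\pm\|+\|\cL\cT^*V_\pm\|_*\lesssim1$. Proposition~\ref{prlayer} and the boundedness of $\Pi_\pm$ on $L^q$ show that the first two terms are $O(\Lambda)$ in $S$.

\emph{Step 5: the remainder.} Let $w=x\partial_xr$ and
\[
c(x)^2=\iint\big(M|w|^2+M^{-1}|\partial_sw|^2\big)ds\,d\omega .
\]
By \eqref{estr}, $\int_0^\infty c(x)^2dx\lesssim1$. Fix $x>0$. On an interval of any length, the increment of a function is bounded by a universal constant times its $H^1$ norm. In the variable $\int M\,ds$ this says that, for $h>0$,
\[
|w(s+h)-w(s)|^2\lesssim\int_s^{s+h}\big(M|w|^2+M^{-1}|\partial_sw|^2\big).
\]
Hence, with norms in $L^2(ds\,d\omega)$,
\[
\|w(\cdot+h)-w\|\lesssim h^{1/2}c(x),\qquad\|w\|\le\nu_0^{-1/2}c(x),\qquad\nu_0=\max(1,x^{-2}).
\]
Decompose $w=\sum_{j\ge0}w_j$ dyadically with respect to $D_s$, at the frequencies $\nu_j=2^j\nu_0$, with $w_0$ containing all frequencies below $\nu_0$. Then $\|w_j\|\lesssim\nu_j^{-1/2}c(x)$ and $\|D_sw_j\|\lesssim\nu_j^{1/2}c(x)$. Lemma~\ref{letang} and \eqref{inter2} give
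\[
\|\cT^*w(x)\|_{L^p_tL^q_y}\lesssim\Lambda\sum_j\nu_j^{-\kappa}c(x)\lesssim\Lambda x^{2\kappa}c(x).
\]

Both $r$ and $\partial_xr$ are in $L^2$, so $\cT^*r(x)=-\int_x^\infty\cT^*w(x')\,dx'/x'$. Young's inequality in the variable $\log x$ gives, for scalar functions $\Phi$,
\[
\Big\|\int_x^\infty\Phi(x')\frac{dx'}{x'}\Big\|_{L^q(\R_+)}\lesssim\|x^{-2\kappa}\Phi\|_{L^2(\R_+)} .
\]
We apply this for each $t$ to $\Phi=\|\cT^*w\|_{L^q_y}$. Since $p\ge2$, Minkowski's inequality then yields
\[
\|\cT^*r\|_S\lesssim\|x^{-2\kappa}\cT^*w\|_{L^2_xL^p_tL^q_y}\lesssim\Lambda\|c\|\lesssim\Lambda .
\]
This proves \eqref{goal} and Theorem~\ref{thlocal}. Theorem~\ref{thmain} follows from Theorems~\ref{thtransfer} and~\ref{thlocal}.\qed

\end{document}
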